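# A uniqueness theorem for continuous Pimsner–Toeplitz algebras, and simplicity of all of Arveson's spectral C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hirshberg, extending a theorem of Arveson, proved that every representation of a continuous product system $G$ of Hilbert bimodules integrates to a homomorphism of the regular algebra $\mathcal W_G$. We determine when this homomorphism is injective. For a nontrivial product system of Hilbert spaces it always is. Thus Arveson's spectral C\*-algebra is always simple, including for systems of type III. It is also purely infinite, and isomorphic to $\mathcal O_2\otimes\mathcal K$. The main new tool is a local time observable, constructed from tensor flips, which exists in every nontrivial Arveson system.

## 1. Introduction

### Setting

Let $A$ be a separable C\*-algebra and $G=(G_t)_{t>0}$ a measurable product system of Hilbert $A$-bimodules, as in [H1]. We make the usual conventions that the fibres are nonzero, the left actions are nondegenerate, multiplication is jointly measurable, and Hilbert spaces are separable. If $A=\mathbb C$, we call $G$ an *Arveson system*. It is *nontrivial* if its fibres are infinite-dimensional. The only alternative is that they are all one-dimensional.

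Elements $e\in G_t$ and $c\in A$ act by left multiplication operators $W_e$ and $W_c$ on the Hilbert module $L^2(G)=\int^\oplus G_t\,dt$. The C\*-algebra $\mathcal W=\mathcal W_G$ is generated by the operators $W_f=\int W_{f(t)}\,dt$, $f\in L^1(G)$. Conjugation by multiplication with $e^{i\lambda t}$ defines the gauge action $\gamma_\lambda$.

A *representation* $\psi$ of $G$ on $H$ consists of a representation of $A$ and a weakly measurable, multiplicative family of bimodule maps $G_t\to B(H)$, with $\psi(e)^*\psi(e')=\psi(\langle e,e'\rangle)$ on each fibre. The spaces
$$H_t=\overline{\operatorname{span}}\,\psi(G_t)H\cong G_t\otimes_AH$$
decrease with $t$, and we require that their union be dense in $H$. Put $\psi(f)=\int\psi(f(t))\,dt$.

### Previously known results

The main theorem of [H1] says that $W_f\mapsto\psi(f)$ extends to a representation of $\mathcal W$, which we also call $\psi$. The case $A=\mathbb C$ is due to Arveson [A3, Theorem 4.6.6]. More precisely, [H1, §3] proves
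$$\|\psi(a)\|\le\|a\otimes_A1_H\|\le\|a\|\qquad(a\in\mathcal W),\tag{1}$$
where $a\otimes_A1_H$ acts on $L^2(G)\otimes_AH$. The second inequality is an equality when $\psi|_A$ is faithful.

For an Arveson system $E$, the algebra $\mathcal W_E$ is the spectral algebra $C^*(E)=\overline{\operatorname{span}}\,W_fW_g^*$ (see Lemma 1). The following was known for nontrivial $E$.

- Arveson proved that $C^*(E)$ is nuclear and has no nontrivial gauge-invariant ideals. He proved that it is simple **if $E$ has a unit**, that is, a nonzero measurable multiplicative section [A1], [A3, Chapter 4].
- For $E$ with a unit, Zacharias proved that $C^*(E)$ is KK-contractible and purely infinite [Z1, Z2].
- Hirshberg proved $KK(\mathcal W_G,\mathcal W_G)=0$ for all $G$ [H2, Theorem 1].

Systems without a unit are said to be of type III. To our knowledge, Arveson's question whether $C^*(E)$ is always simple has remained open for these systems. See [A4, §4] and [HZ] for accounts of the subject.

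### New results

We improve the inequality (1) to an equality.

**Theorem A.** *Let $E$ be any nontrivial Arveson system. Every nonzero representation $\psi$ of $E$ satisfies $\|\psi(a)\|=\|a\|$ for all $a\in C^*(E)$. The algebra $C^*(E)$ is simple and purely infinite, and*
$$C^*(E)\cong\mathcal O_2\otimes\mathcal K .$$

Nontriviality is necessary, since the trivial system gives the classical Wiener–Hopf algebra. Theorem A follows from a result with arbitrary coefficients.

**Theorem B.** *Let $X$ be any product system of $A$-bimodules, $E$ a nontrivial Arveson system, and $G_t=X_t\otimes E_t$.*

1. *Every representation $\psi$ of $G$ satisfies $\|\psi(a)\|=\|a\otimes_A1_H\|$ for all $a\in\mathcal W_G$. In particular, $\psi$ is faithful on $\mathcal W_G$ whenever it is faithful on $A$, and every closed ideal of $\mathcal W_G$ is gauge-invariant.*
2. *If $A$ is simple, then $\mathcal W_G$ is simple and purely infinite.*

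For general systems we give a necessary and sufficient condition. Write $\mathcal K_t^\psi=\overline{\operatorname{span}}\,\psi(G_t)\psi(G_t)^*$.

**Theorem C.** *Let $\psi$ be a representation of any product system $G$ of $A$-bimodules. Then $\|\psi(a)\|=\|a\otimes_A1_H\|$ for all $a\in\mathcal W_G$ if and only if both of the following hold:*

- **(C1)** *the kernel of $\psi$ in $\mathcal W_G$ is gauge-invariant;*
- **(C2)** *$\psi(A)\cap\mathcal K^\psi_t=0$ for every $t>0$.*

*In particular, if $\psi|_A$ is faithful, these conditions characterize faithfulness on $\mathcal W_G$.*

Theorem C is a continuous counterpart of the uniqueness theorems for a single bimodule in [FR, Ka]. A discrete relative of Theorem B(2) is in [Ku].

Section 3 contains the new construction that replaces a unit. The other ingredients have known antecedents. Compression by weakly null vectors goes back to Cuntz's treatment of $\mathcal O_\infty$ [C], and tensoring a representation with the shift comes from [A3, H1].

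## 2. Preliminaries

For $e\in G_t$ and $g\in G_s$ with $s>t$, let $e^*g\in G_{s-t}$ be the image of $g$ under the adjoint of $d\mapsto ed$. Then
$$\psi(e)^*\psi(g)=\psi(e^*g),\qquad (W_e^*h)(s)=e^*h(s+t).$$
Let $\mathcal S_R$ be the space of bounded measurable sections vanishing outside $(0,R]$. For $h\in\mathcal S_R$, the symbol $\|h\|$ means the norm in $L^2(G)$.

Since $G_t\otimes_AG_s=G_{t+s}$, the vectors $W_eh$ with $e\in G_t$ and $h\in\mathcal S_R$ span a dense subspace of $\int^\oplus_{(t,t+R]}G_s\,ds$. Hence, for each $R>0$,
$$\mathcal S_R\cup\{W_eh: e\in G,\ h\in\mathcal S_R\}\quad\text{is total in }L^2(G).\tag{2}$$
For the same reason, $e\mapsto W_e\otimes_A1_H$ is a representation of $G$ for any representation of $A$ on $H$. We call it the *induced* representation.

**Lemma 1.**

(a) *$\mathcal W=\overline{\operatorname{span}}\{W_fW_g^*:f,g\in L^1(G)\}$, and the operators $W_e$ and $W_c$ are multipliers of $\mathcal W$.*

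(b) *The integrated form of a representation $\psi$ is nondegenerate. Its extension to multipliers sends $W_e$ to $\psi(e)$ and $W_c$ to $\psi(c)$.*

(c) *Every nondegenerate representation of $\mathcal W$ is an integrated form.*

(d) *$\mathcal W$ is not unital.*

*Proof.* (a) Let $L=\{W_f:f\in L^1(G)\}$. Convolution gives $LL\subset L$. Splitting the double integral along the diagonal gives $W_f^*W_g=W_p+W_q^*$, where
$$p(s)=\int f(t)^*g(t+s)\,dt,\qquad q(s)=\int g(t)^*f(t+s)\,dt.$$
Thus $\mathcal R=\overline{\operatorname{span}}(L\cup LL^*)$ is a closed right ideal, and $\mathcal R+\mathcal R^*$ is dense in $\mathcal W$. A proper closed right ideal is annihilated by a state, which then annihilates its adjoint too. So $\mathcal R=\mathcal W$, and
$$\mathcal W=\overline{\operatorname{span}}\,\mathcal R\mathcal R^*=\overline{\operatorname{span}}\,LL^*.$$
The multiplier assertion follows from $W_cL\subset L$, $W_eL\subset L$ and $W_e^*L\subset L+L^*$.

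(b) Suppose $\xi\perp\psi(L)H$. Test against a countable dense subset of $H$ and a countable pointwise total family of bounded sections, cut off to bounded Borel sets. This gives $\xi\perp H_t$ for almost every $t$, so $\xi=0$. The second assertion follows from $\psi(W_eW_f)=\psi(e)\psi(f)$ and the same identity for $c$.

(c) Extend the given representation $\pi$ to multipliers, and put $\psi(e)=\pi(W_e)$ and $\psi(c)=\pi(W_c)$. The function $t\mapsto W_{f(t)}W_g$ is Bochner integrable with integral $W_fW_g$, and $\pi(L)H$ is total by (a). Hence $\psi$ is weakly measurable, $\psi(f)=\pi(W_f)$, and $\bigcup_tH_t$ is dense.

(d) Let $Q_t\ne0$ be multiplication by $1_{(0,t]}$ on $L^2(G)$. Since $\|W_g^*Q_t\|\le\int_0^t\|g(s)\|\,ds$, we have $\|aQ_t\|\to0$ as $t\to0$ for every $a\in\mathcal W$. A unit of $\mathcal W$ would be the identity of $L^2(G)$, by (b) applied to a representation induced from a faithful representation of $A$. This is impossible. ∎

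## 3. A local time observable

Let $E$ be a nontrivial Arveson system.

**Proposition 2.** *For every $T>0$ there are $\delta>0$, a unit vector $v\in E_T$, and isometries $V_j\in B(E_T)$, $j\in\mathbb Z$, with mutually orthogonal ranges, such that*
$$(V_j\otimes1_{E_s})(ev)=e^{2\pi ijs/\delta}\;e\,(V_jv)\qquad(0<s\le\delta,\ e\in E_s).\tag{3}$$

On the left of (3), the vector $ev\in E_{s+T}$ is viewed in $E_T\otimes E_s$.

*Proof.* Every Arveson system is the product system of an $E_0$-semigroup ([A2]; see [S] for a short proof). So there are a Hilbert space $\mathfrak H\ne0$ and associative identifications $\mathfrak H=E_t\otimes\mathfrak H$ with the following property. The maps $\sigma_t(Y)=1_{E_t}\otimes Y$ form a semigroup of normal unital endomorphisms of $B(\mathfrak H)$, and $t\mapsto\sigma_t(Y)$ is strongly continuous on $[0,\infty)$.

Identify $B(E_t)$ with $\mathcal N_t=B(E_t)\otimes1_{\mathfrak H}$. The inclusion $\mathcal N_t\subset\mathcal N_{t+s}$ is then $Y\mapsto Y\otimes1_{E_s}$, while $\sigma_s:\mathcal N_t\to\mathcal N_{s+t}$ is $Y\mapsto1_{E_s}\otimes Y$. Put $\ell=T/6$.

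**Step 1: an operator commuting with its small translates.** Define a self-adjoint unitary $F\in\mathcal N_{3\ell}$ by
$$F(e_1e_2e_3)=e_3e_2e_1\qquad(e_1,e_2,e_3\in E_\ell),$$
and let $F_t=\sigma_t(F)$. For $0\le t\le\ell$ we have $F_t\in\mathcal N_{4\ell}$. On $E_{4\ell}=E_{2\ell}\otimes E_{2\ell}$, the operator $F_t$ exchanges the tensor factors lying over $[t,t+\ell]$ in the two copies of $E_{2\ell}$.

Given $s,t\in[0,\ell]$, factor both copies of $E_{2\ell}$ at the points $s,t,s+\ell,t+\ell$. Each of $F_s$ and $F_t$ is a product of flips of corresponding factors, and these flips commute. Hence $\{F_t:0\le t\le\ell\}$ generates an **abelian** von Neumann algebra $\mathcal D\subset\mathcal N_{4\ell}$.

On $E_\ell^{\otimes4}$, the operators $F_0$ and $F_\ell$ are the transpositions $(13)$ and $(24)$, so they differ. By the semigroup law, $t\mapsto F_t$ is not constant on $[0,\ell/2]$.

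**Step 2: a crossing time.** This step is the classical construction of a local cross-section for a flow, carried out in $\mathcal D$.

For real $\varphi\in C_c^\infty(0,\ell/2)$, put
$$Z_t=\int\varphi(s-t)F_s\,ds=\sigma_t(Z_0).$$
This is a norm-smooth family of self-adjoint operators with $Z_t'=\sigma_t(Z_0')$. For $0\le t\le\ell/2$, both $Z_t$ and $Z'_t$ lie in $\mathcal D$. By Step 1 we can choose $\varphi$ with $Z_0'\ne0$. After multiplying $\varphi$ by a real constant, we may assume
$$p:=1_{(1,\infty)}(Z_0')\ne0.$$
Choose $0<\delta\le\ell/4$ such that $\|Z_t'-Z_s'\|\le\frac12$ for $s,t\in[0,2\delta]$. For these $s,t$, the projection $p_s=\sigma_s(p)$ lies in $\mathcal D$ and $Z_t'p_s\ge\frac12p_s$. Therefore
$$(Z_{t'}-Z_t)p_s\ge\tfrac12(t'-t)p_s\qquad(0\le t\le t'\le2\delta).\tag{4}$$

Choose $\theta\in\mathbb R$ with $p\,1_{(\theta-\delta/2,\,\theta]}(Z_0)\ne0$. Define
$$q_t=1_{(-\infty,\theta]}(Z_t)=\sigma_t(q_0),\qquad r=p\,q_0(1-q_\delta),\qquad \tau=\int_0^{2\delta}q_t\,dt.$$
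Then $r,\tau\in\mathcal D$ and $0\le\tau\le2\delta$. By (4), $r\ge p\,1_{(\theta-\delta/2,\theta]}(Z_0)$, so $r\neq0$.

Fix $s\in[0,\delta]$. We have $\sigma_s(r)=p_sq_s(1-q_{s+\delta})\in\mathcal D$. By (4) and commutativity, $q_tp_s$ decreases with $t\in[0,2\delta]$. So $q_t\sigma_s(r)$ equals $\sigma_s(r)$ for $0\le t\le s$, and equals $0$ for $s+\delta\le t\le2\delta$. Thus
$$\tau\sigma_s(r)=\Big(s+\int_s^{s+\delta}q_t\,dt\Big)\sigma_s(r)=\sigma_s\Big(\Big(s+\int_0^\delta q_t\,dt\Big)r\Big).$$
Comparing with the case $s=0$, we obtain
$$\tau\,\sigma_s(r)=\sigma_s\big((\tau+s)r\big)\qquad(0\le s\le\delta).$$
Let $\Pi$ be the spectral measure of $\tau$. Since $\tau$ commutes with both $r$ and $\sigma_s(r)$, functional calculus gives
$$\Pi(\Delta+s)\,\sigma_s(r)=\sigma_s(\Pi(\Delta)r)\qquad(0\le s\le\delta,\ \Delta\subset\mathbb R\text{ Borel}).\tag{5}$$

**Step 3: isometries placed at a fixed distance from the crossing time.** Choose isometries $S_j\in\mathcal N_\ell$, $j\in\mathbb Z$, with orthogonal ranges, and put
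$$Y_j(t)=e^{2\pi ijt/\delta}\,\sigma_{4\ell+t}(S_j)\qquad(t\ge0).$$
These operators commute with $\mathcal N_{4\ell}$, and they lie in $\mathcal N_T$ when $t\le2\delta$. For a partition of $[0,\infty)$ into intervals $\Delta_m=[t_m,t_{m+1})$, consider the finite sums
$$\sum_mY_j(t_m)\Pi(\Delta_m),\qquad j\in\mathbb Z.$$
They are isometries in $\mathcal N_T$ with orthogonal ranges.

These sums converge strongly as the mesh tends to $0$. Indeed, in $\mathfrak H=E_{4\ell}\otimes\mathfrak H$, the measure $\Pi$ acts on the first factor and $Y_j$ on the second. On a vector $\zeta\otimes\xi$, two sums of mesh at most $\eta$ therefore differ in norm by at most
$$\|\zeta\|\,\sup\{\|(Y_j(t)-Y_j(t'))\xi\|:t,t'\in[0,2\delta],\ |t-t'|\le\eta\}.$$
The limits $V_j\in\mathcal N_T$ are again isometries with orthogonal ranges.

Let $0\le s\le\delta$. By (5), $\Pi([0,s))\sigma_s(r)=0$. Also $Y_j(t+s)=e^{2\pi ijs/\delta}\sigma_s(Y_j(t))$. Using (5) again,
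$$V_j\sigma_s(r)=\lim\sum_mY_j(t_m+s)\Pi(\Delta_m+s)\sigma_s(r)=e^{2\pi ijs/\delta}\sigma_s(V_jr).$$
This is an identity in $\mathcal N_{T+s}=B(E_{T+s})$. Choose a unit vector $v\in rE_T$ and apply the identity to $ev$ to get (3). ∎

## 4. A compression lemma

Here $G$ is arbitrary. Let $\rho$ be a representation of $G$ on $K$, and let $R,\varepsilon>0$. An *$(R,\varepsilon)$-sequence for $\rho$* consists of a Hilbert space $K_0$, linear maps $J_n:\mathcal S_R\to B(K_0,K)$, and linear contractions $\Phi_n:A\to B(K_0)$. For all $h,k\in\mathcal S_R$, $t>0$ and $e\in G_t$, they must satisfy:

- **(J1)** $J_n(h)^*J_n(k)=\Phi_n(\langle h,k\rangle)$.
- **(J2)** $\rho(e)^*J_n(h)=J_n(W_e^*h)$ if $h$ vanishes on $(0,t]$.
- **(J3)** $\|\rho(e)^*J_n(h)\|\to0$ if $h$ vanishes on $(t-\varepsilon,\infty)$.

**Lemma 3.** *Let $a\in\mathcal W$, $h\in\mathcal S_R$ and $\eta>0$. There is $\varepsilon_0>0$, depending only on $a,h,\eta$, such that every $(R,\varepsilon)$-sequence with $\varepsilon\le\varepsilon_0$ satisfies*
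$$\limsup_n\big\|J_n(h)^*\rho(a)J_n(h)-\Phi_n(\langle h,ah\rangle)\big\|<\eta.$$

*Proof.* By (J1), each $J_n$ extends to a contraction on the closure of $\mathcal S_R$ in $L^2(G)$. This closure is invariant under all $W_e^*$ and $W_f^*$.

For $e\in G_t$, write $h=h_1+h_2+h_3$, with the terms supported in $(t,\infty)$, $(t-\varepsilon,t]$ and $(0,t-\varepsilon]$ respectively. Then $W_e^*h=W_e^*h_1$ and $\|h_2\|\le\|h\|_\infty\sqrt\varepsilon$. By (J2) and (J3),
$$\limsup_n\|\rho(e)^*J_n(h)-J_n(W_e^*h)\|\le\|e\|\,\|h\|_\infty\sqrt\varepsilon.$$
The norm on the left is at most $2\|e\|\|h\|$ for every $n$. We may therefore integrate with $e=f(t)$ and apply the reverse Fatou lemma:
$$\limsup_n\|\rho(f)^*J_n(h)-J_n(W_f^*h)\|\le\|f\|_1\|h\|_\infty\sqrt\varepsilon.$$
Now $J_n(W_f^*h)^*J_n(W_g^*h)=\Phi_n(\langle h,W_fW_g^*h\rangle)$. So for $a_0=\sum_{i=1}^mW_{f_i}W_{g_i}^*$, the limit superior in the lemma is at most
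$$2\|a-a_0\|\,\|h\|^2+2\sqrt\varepsilon\,\|h\|\,\|h\|_\infty\sum_i\|f_i\|_1\|g_i\|_1.$$
Choose $a_0$ by Lemma 1(a) to make the first term less than $\eta/2$, and then choose $\varepsilon_0$. ∎

## 5. Proof of Theorem B

Let $G=X\otimes E$, and let $\psi$ be a representation of $G$ on $H$. Fix $T>0$, and take $\delta,v,V_j$ from Proposition 2.

**Lemma 4.** *Fix $x\in X_T$ with $\|x\|\le1$. For $h\in\mathcal S_\delta$, the series*
$$J(h)=\delta^{-1/2}\sum_{j\in\mathbb Z}\psi(h)\,\psi(x\otimes V_jv)$$
*converges strongly. Moreover:*

(a) $J(h)^*J(k)=\psi(\langle x,\langle h,k\rangle x\rangle)$.

(b) *$\psi(e)^*J(h)=J(W_e^*h)$ if $e\in G_t$ and $h$ vanishes on $(0,t]$.*

(c) $J(h)\psi(\mathcal W)\subset\psi(\mathcal W)$.

*Proof.* The operators $1_{X_T}\otimes V_j$ induce isometries $\hat V_j$ with orthogonal ranges on $H_T\cong G_T\otimes_AH$. For $z\in X_{T+s}$ and $u\in E_{T+s}$, they satisfy
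$$\hat V_j\psi(z\otimes u)=\psi\big(z\otimes(V_j\otimes1_{E_s})u\big).$$
So (3) gives, first for elementary tensors and then for all $g\in G_s$ with $0<s\le\delta$,
$$\hat V_j\psi(g)\psi(x\otimes v)=e^{2\pi ijs/\delta}\,\psi(g)\psi(x\otimes V_jv).$$
For $\xi\in H$, put $\beta(s)=\psi(h(s))\psi(x\otimes v)\xi\in H_T$. The $j$th term of the series, applied to $\xi$, is then
$$\hat V_j\Big(\delta^{-1/2}\int_0^\delta e^{-2\pi ijs/\delta}\beta(s)\,ds\Big).$$
Thus the terms have mutually orthogonal ranges. Parseval's identity gives convergence and
$$\|J(h)\xi\|^2=\int_0^\delta\|\beta(s)\|^2ds=\big\langle\xi,\psi(\langle x,\langle h,h\rangle x\rangle)\xi\big\rangle.$$
Polarization gives (a). Part (b) holds term by term, because $\psi(e)^*\psi(h(s))=\psi(e^*h(s))$ for $s>t$.

For (c), put
$$z_N=\delta^{-1/2}\sum_{|j|\le N}W_hW_{x\otimes V_jv}\in\mathcal W,\qquad c=\langle x,\langle h,h\rangle x\rangle.$$
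The computation above applies to every representation of $G$. By Lemma 1(c), $W_c-z_N^*z_N$ therefore decreases strongly to $0$ in every nondegenerate representation of $\mathcal W$.

For $b\in\mathcal W$, the positive elements $b^*(W_c-z_N^*z_N)b$ thus decrease to $0$ in every state. By Dini's theorem on the quasi-state space, they tend to $0$ in norm. By orthogonality of the terms,
$$\|(J(h)-\psi(z_N))\psi(b)\|^2=\|\psi(b^*(W_c-z_N^*z_N)b)\|\to0.$$
Hence $J(h)\psi(b)\in\psi(\mathcal W)$. ∎

Now let $0<\varepsilon\le\delta/2$, and let $y\in X_\varepsilon$ with $\|y\|\le1$. In $E_{\varepsilon/2}$, choose an orthonormal sequence $(u_n)$ and a unit vector $u$. Put
$$w_n=y\otimes u_nu\in G_\varepsilon.$$
For $h\in\mathcal S_{\delta/2}$, let $hw_n\in\mathcal S_\delta$ be the section $s\mapsto h(s-\varepsilon)w_n$, taken to be $0$ for $s\le\varepsilon$. For an integer $m\ge1$, define the row operators
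$$J_n(h)=\big(J(hw_{n+1}),\dots,J(hw_{n+m})\big):H^m\to H.$$

**Lemma 5.** *These maps form a $(\delta/2,\varepsilon)$-sequence for $\psi$, with*
$$\Phi_n(c)=\psi(\langle yx,c\,yx\rangle)\otimes1_m.$$

*Proof.* We have $\langle hw_n,kw_{n'}\rangle=\langle u_n,u_{n'}\rangle\,\langle y,\langle h,k\rangle y\rangle$, so Lemma 4(a) gives (J1). If $e\in G_t$ and $h$ vanishes on $(0,t]$, then $W_e^*(hw_n)=(W_e^*h)w_n$, so Lemma 4(b) gives (J2).

For (J3), first note that
$$\|d^*w_n\|\to0\qquad(d\in G_s,\ \varepsilon/2\le s<\varepsilon).\tag{6}$$
Indeed, it suffices to check this when $d=x'\otimes u'u''$ with $u'\in E_{\varepsilon/2}$, omitting $u''$ if $s=\varepsilon/2$. In that case the norm is at most a constant times $|\langle u',u_n\rangle|$.

Let $e\in G_t$, and let $h$ vanish on $(t-\varepsilon,\infty)$. We must show that $\|\psi(e)^*J(hw_n)\|\to0$. Splitting $h$ into finitely many pieces, we may assume it is supported in $(s_0,s_0+\varepsilon/2]$, where $0\le s_0<t-\varepsilon$.

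Put $t_0=s_0+\varepsilon<t$. Products $e'e''$ with $e'\in G_{t_0}$ are total in $G_t$, so it suffices to treat $\psi(e')^*J(hw_n)$. The section $hw_n$ vanishes on $(0,t_0]$. By Lemma 4(a) and (b),
$$\|\psi(e')^*J(hw_n)\|^2\le\int_{s_0}^{s_0+\varepsilon/2}\|e'^*(h(s)w_n)\|^2ds=\int_{s_0}^{s_0+\varepsilon/2}\|(h(s)^*e')^*w_n\|^2ds.$$
Here $h(s)^*e'\in G_{t_0-s}$ and $\varepsilon/2\le t_0-s<\varepsilon$. The integral tends to $0$ by (6) and dominated convergence. ∎

We also need a standard norm formula. Let $Y$ be a Hilbert $A$-module, $S$ a positive adjointable operator on $Y$, and $\pi$ a representation of $A$. Then
$$\|S\otimes_\pi1\|=\sup_{\|y\|\le1}\|\pi(\langle y,Sy\rangle)\|,$$
as one sees by passing to the quotient Hilbert module $Y/Y\ker\pi$. Apply this twice, using $H_{\varepsilon+T}\cong(X_\varepsilon\otimes_AX_T\otimes_AH)\otimes E_{\varepsilon+T}$. For $c\in A_+$ we get
$$\|\psi(c)|_{H_{\varepsilon+T}}\|=\sup\big\{\|\psi(\langle yx,c\,yx\rangle)\|:y\in X_\varepsilon,\ x\in X_T,\ \|x\|,\|y\|\le1\big\}.\tag{7}$$

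### Proof of part 1

By (1), it suffices to show that $a\ge0$ and $\psi(a)=0$ imply $a\otimes_A1_H=0$.

Let $h\in\mathcal S_{\delta/2}$, $c=\langle h,ah\rangle$ and $\eta>0$. Take $\varepsilon\le\min(\varepsilon_0,\delta/2,T)$, with $\varepsilon_0$ from Lemma 3. Lemmas 3 and 5 give $\|\psi(\langle yx,c\,yx\rangle)\|<\eta$ for all $x,y$ as in (7). Since $H_{2T}\subset H_{\varepsilon+T}$, it follows that $\|\psi(c)|_{H_{2T}}\|\le\eta$. As $\eta$ was arbitrary,
$$a^{1/2}h\otimes\xi=0\qquad(h\in\mathcal S_{\delta/2},\ \xi\in H_{2T}).$$

The same argument applied to $W_e^*aW_e\in\ker\psi$ gives $a^{1/2}W_eh\otimes\xi=0$. By (2), $a^{1/2}k\otimes\xi=0$ for all $k\in L^2(G)$ and $\xi\in H_{2T}$. Finally, $T>0$ was arbitrary and $\bigcup_TH_{2T}$ is dense. Hence $a\otimes_A1_H=0$.

By Lemma 1(c), every proper closed ideal is therefore the kernel of an induced representation. Such kernels are gauge-invariant, because $\gamma$ is implemented by unitaries on $L^2(G)$.

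### Proof of part 2

Let $A$ be simple. Take $\psi$ faithful on $\mathcal W$, and suppress it from the notation. Write $b\precsim a$ if $b$ is a norm limit of elements $z^*az$ with $z\in\mathcal W$. We show that $b\precsim a$ for all $a,b\in\mathcal W_+$ with $a\ne0$. Since $\mathcal W\not\cong\mathbb C$, this proves that $\mathcal W$ is simple and purely infinite [R, §4.1].

By (2), there are $h\in\mathcal S_{\delta/2}$ and an element $a'$, equal either to $a$ or to some $W_e^*aW_e$, such that $c=\langle h,a'h\rangle$ has norm $2$. Note that $a'\precsim a$. Choose $\varepsilon\le\min(\varepsilon_0,\delta/2)$, where $\varepsilon_0$ is given by Lemma 3 for $a'$, $h$ and $\eta=1$.

The simple algebra $A$ acts faithfully on $H_{\varepsilon+T}\neq0$. By (7), we can choose $x,y$ such that $c'=\langle yx,c\,yx\rangle$ has norm greater than $1$. Put $c_0=(c'-1)_+\neq0$.

Since $A$ is simple, finite sums $\sum_id_i^*c_0^3d_i$ with $d_i\in A$ are dense in $A_+$. An approximate unit of $A$ converges strictly to $1$ in $M(\mathcal W)$, by nondegeneracy of the left actions and dominated convergence. Hence $b$ is a norm limit of elements
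$$b'=\sum_{i=1}^mb^{1/2}d_i^*c_0^3d_ib^{1/2}.$$

Fix one such $b'$, and use Lemma 5 with this $m$. Since $\varepsilon_0$ does not depend on $m$, Lemma 3 gives, for large $n$,
$$J_n(h)^*a'J_n(h)\ge(c'-1)\otimes1_m.$$
By Lemma 4(c), the operator $z=\sum_{i=1}^mJ(hw_{n+i})\,c_0d_ib^{1/2}$ belongs to $\mathcal W$. Since $c_0(c'-1)c_0=c_0^3$, we have $z^*a'z\ge b'$. Thus $b'\precsim a'\precsim a$, and so $b\precsim a$. ∎

## 6. Proof of Theorem A

Apply Theorem B with $A=X_t=\mathbb C$. Every nonzero representation is isometric, and $C^*(E)=\mathcal W_E$ is simple and purely infinite.

The algebra is separable, and it is nonunital by Lemma 1(d). It is therefore stable, by Zhang's theorem that a separable purely infinite simple C\*-algebra is either unital or stable [R, §4.1].

It is nuclear [A1], and $KK(C^*(E),C^*(E))=0$ by [H2, Theorem 1]. Hence it is KK-equivalent to $\mathcal O_2\otimes\mathcal K$. The Kirchberg–Phillips theorem [R, Theorem 8.4.1] says that KK-equivalent stable, separable, nuclear, purely infinite simple C\*-algebras are isomorphic. This gives $C^*(E)\cong\mathcal O_2\otimes\mathcal K$. ∎

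## 7. Proof of Theorem C

**Necessity.** Suppose the norms agree. Then $\ker\psi$ is the kernel of an induced representation, so (C1) holds.

Suppose $\psi(c)\in\mathcal K_t^\psi$. Then $\psi(c)=\psi(k)$ for some $k$ in the C\*-subalgebra $\overline{\operatorname{span}}\{W_eW_{e'}^*:e,e'\in G_t\}$ of $M(\mathcal W)$. Thus $(W_c-k)\mathcal W\subset\ker\psi$. The induced representation is nondegenerate and has the same kernel, so $(W_c-k)\otimes_A1_H=0$.

The operator $k$ annihilates $\mathcal S_t$. Hence
$$\int_0^t\|\psi(c)\psi(h(s))\xi\|^2ds=\|W_ch\otimes\xi\|^2=0\qquad(h\in\mathcal S_t,\ \xi\in H).$$
So $\psi(c)H_s=0$ for almost every $s<t$, and therefore $\psi(c)=0$. This proves (C2).

**Sufficiency.** Assume (C1) and (C2). Let $U_t$ be translation by $t$ on $L^2(\mathbb R)$, and define a representation of $G$ on $L^2(\mathbb R,H)$ by
$$\rho(e)=\psi(e)\otimes U_t\quad(e\in G_t),\qquad \rho(c)=\psi(c)\otimes1.$$
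The Fourier transform identifies $\rho$ with $\int^\oplus\psi\circ\gamma_\lambda\,d\lambda$. By (C1), $\rho$ vanishes on $\ker\psi$.

Fix $R,\varepsilon>0$. Let $(p_n)$ be an approximate unit of positive contractions for $\mathcal K_\varepsilon^\psi$, and put $y_n=1-p_n$. Then $\|\psi(d)^*y_n\|\to0$ for $d\in G_\varepsilon$, and hence for $d\in G_s$ whenever $s\ge\varepsilon$. For $h\in\mathcal S_R$, extended by zero to $\mathbb R$, define
$$(J_n(h)\xi)(s)=\psi(h(s))y_n\xi,\qquad \Phi_n(c)=y_n\psi(c)y_n.$$
Conditions (J1) and (J2) are immediate. If $e\in G_t$ and $h$ vanishes on $(t-\varepsilon,\infty)$, then
$$\|\rho(e)^*J_n(h)\|^2\le\int_{(0,t-\varepsilon]}\|\psi(h(s)^*e)^*y_n\|^2ds\to0,$$
so (J3) holds as well.

The algebra $\mathcal K_\varepsilon^\psi$ is an ideal in $\psi(A)+\mathcal K_\varepsilon^\psi$. By (C2), the quotient map is isometric on $\psi(A)$. Since $\Phi_n(c)-\psi(c)\in\mathcal K_\varepsilon^\psi$, we have $\|\Phi_n(c)\|\ge\|\psi(c)\|$.

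Let $a\in\ker\psi$ be positive, so that $\rho(a)=0$. Since $\varepsilon$ is arbitrary, Lemma 3 gives $\psi(\langle h,ah\rangle)=0$ for all $R$ and all $h\in\mathcal S_R$. Thus $a\otimes_A1_H=0$. Together with (1), this proves equality of the norms. ∎

As an application, we obtain a continuous version of the Fowler–Raeburn theorem [FR, Theorem 2.1], with no hypothesis on the gauge action.

**Corollary 6.** *Let $\psi$ be a representation of any product system $G$ of $A$-bimodules. If $A$ acts faithfully on $H\ominus H_t$ for every $t>0$, then $\psi$ is faithful on $\mathcal W_G$.*

*Proof.* Let $P_t$ be the projection onto $H_t$, with $P_0=1$. For $e\in G_s$ we have $\psi(e)H_t\subset H_{s+t}$ and $\psi(e)^*H_{s+t}\subset H_t$. Hence $P_{s+t}\psi(e)=\psi(e)P_t$.

In particular, $\bigcap_tH_t$ reduces $\psi$. Restricting to its orthogonal complement preserves the hypothesis, so we may assume $P_t\to0$ strongly. The unitaries $-\int_0^\infty e^{i\lambda t}\,dP_t$ then implement the gauge action, which gives (C1). The algebra $\mathcal K_t^\psi$ annihilates $H\ominus H_t$, which gives (C2). Now apply Theorem C. ∎
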